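\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Equidistribution and Berry's conjecture]{Shrinking scale equidistribution and Berry's conjecture on almost every negatively curved surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on almost every negatively curved surface, for Gaussian measures on a conformal class, all Laplace eigenfunctions behave like monochromatic random waves. At frequency $\lambda$ they are equidistributed and locally Gaussian on every ball of radius much larger than $(\log\lambda)/\lambda$, and their maxima are $O(\sqrt{\log\lambda})$. The proof counts geodesics to reach a polynomially short spectral window, and then shrinks the window using a matrix Khintchine bound.
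\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g_0)$ be a smooth, closed, connected surface of negative curvature. Let $\psi_k$ be a real orthonormal basis of eigenfunctions, with frequencies $\omega_k$. Given weights $a_k>0$ and independent standard Gaussians $Z_k$, put
\begin{equation}\label{metric}
g=\rho g_0,\qquad \rho=1+\sum_k a_kZ_k\psi_k .
\end{equation}
We study the real solutions of $\Delta_gu+\lambda^2u=0$, normalized so that $u^2$ has average $1$. The metric is sampled once and does not depend on $\lambda$. By \emph{Berry's wave} we mean the centered Gaussian field on $\R^2$ with covariance $J_0(|y-y'|)$.

\begin{theorem}\label{main}
There are a number $p_0$ and a function $p(\omega)\to\infty$ with the following property. Suppose that $\omega_k^{-p(\omega_k)}\le a_k\le\omega_k^{-p_0}$ for large $k$. Then, almost surely on the event that $g$ is a metric of negative curvature, the following hold along every sequence of eigenfunctions with $\lambda\to\infty$.
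\begin{enumerate}
\item[(i)] If $r\lambda/\log\lambda\to\infty$, then
\[
\sup_{z\in M}\Big|\frac1{\vol B_r(z)}\int_{B_r(z)}u^2-1\Big|\to0 .
\]
\item[(ii)] For such $r$ and arbitrary centers $z$, choose $x\in B_r(z)$ and an orthonormal frame at $x$ uniformly at random. Then the finite-dimensional distributions of $y\mapsto u(\exp_x(y/\lambda))$ converge to those of Berry's wave.
\item[(iii)] $\|u\|_\infty=O(\sqrt{\log\lambda})$.
\item[(iv)] If moreover $a_k\ge\omega_k^{-p}$ for a fixed $p$ and large $k$, then $\|u\|_\infty\asymp\sqrt{\log\lambda}$, and the conclusion of {\rm(i)} fails for $r=c(\log\lambda)/\lambda$ with $c$ small.
\end{enumerate}
\end{theorem}

The weights may decay like any large power. They may also decay faster than all powers, in which case $g$ is $C^\infty$. The law of $\rho$ has full support, so the smooth metrics satisfying (i)--(iii) are dense among negatively curved metrics.

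The proof treats a small part of (\ref{metric}) as a Brownian motion, as set up in Sections~\ref{s2} and~\ref{s3}. Section~\ref{s4} uses the geodesic flow to show that this noise resembles a GOE matrix in a window of length $\lambda^{-c}$. Sections~\ref{s5} and~\ref{s6} carry the resemblance down almost to the level spacing. In Section~\ref{s7} we deduce that each eigenfunction is close to a wave with independent random signs, and finish with a union bound.

Berry \cite{Be} proposed random waves as a model for chaotic eigenfunctions. The case $B_r(z)=M$ of (ii) is his conjecture as formulated in \cite{ABL,In}, where it is shown to imply quantum unique ergodicity (QUE). QUE was conjectured in negative curvature by Rudnick and Sarnak \cite{RS}, and proved for Hecke eigenfunctions on compact arithmetic surfaces by Lindenstrauss \cite{Li}. Part (iii) is a strong form, for almost every metric, of Sarnak's conjectured bound $\lambda^\epsilon$ \cite{Sa}.

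For random superpositions of eigenfunctions, de Courcy-Ireland \cite{dCI} proved the analogue of (i) when $r\lambda/\log^2\lambda\to\infty$, following Han and Tacy \cite{HT}. The analogue of (iii) is due to Burq and Lebeau \cite{BL}. For eigenfunctions themselves on a general negatively curved manifold, Han \cite{Ha} and Hezari--Rivi\`ere \cite{HR} reach $r=(\log\lambda)^{-c}$ along a subsequence of density one. Recent work treats third moments \cite{WZ}, and fourth moments on the modular surface \cite{4th}. Random perturbations have been studied by Chatterjee--Galkowski \cite{CG}, whose operators are not Laplacians, by Ingremeau--Vogel \cite{IV1,IV2}, who propagate states under perturbations depending on $\lambda$, and by Moy \cite{Mo} for smoothed eigenvalue statistics.

Several ideas below are borrowed. The pairing of geodesics is a crude form of the diagonal approximation with encounters \cite{SR}. Long-time WKB expansions in negative curvature appear in \cite{IR,IV1}. Lemma~\ref{unique} adapts the regularity theory of Anosov vector fields \cite{FS}. The resolvent flows follow the practice of random matrix theory \cite{BY,SW}.

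\section{Two-point function}\label{s2}

Fix $\delta_0=10^{-3}$, a large absolute integer $k_0$, and a small $\kappa>0$. We work near frequency $1/h$, put $b=h^\kappa$, and assume that
\begin{equation}\label{amp}
a_k\ge h^{1/2}\quad\text{whenever }\omega_k\le b^{-2}.
\end{equation}
Let $k_z(x)=k(d_{g_0}(x,z)/b)$, where $k\ge0$ is a smooth bump equal to $1$ near $0$, and let $K_b$ be the operator with this kernel.

If $p_0$ is large, the modes above $h^{-\delta_0}$ contribute $O(h^{10})$ to $\rho$ in $C^{k_0}$, with overwhelming probability. By (\ref{amp}), the covariance of the other modes dominates that of $hb^{-9/2}K_b(\text{white noise})$ truncated at frequency $b^{-2}$. This truncation costs $O(h^\infty)$. Therefore
\[
\rho=\rho_*\Big(1-2h\sum_a\beta_a(s_*)V_a\Big)+O(h^{10}),\qquad
V_a=c_*b^{-3/2}\rho_*^{-1}K_b\psi_a\quad(\omega_a\le b^{-2}).
\]
Here $\rho_*$ has frequencies at most $h^{-\delta_0}$, the $\beta_a$ are independent Brownian motions given $\rho_*$, and $s_*=b^{-6}/4c_*^2$.

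We condition on $\rho_*$. We assume that $g_*=\rho_*g_0$ and its inverse lie in a fixed bounded subset of $C^{k_0}$, with curvature bounded above by a negative constant. All estimates are uniform over such metrics. On $L^2(M,g_*)$ define, for $0\le s\le1$,
\[
H_s=\frac{-h^2\Delta_{g_*}-1}{2h}+\mathcal V_s,\qquad
\mathcal V_s=\sum_a\beta_a(s_*-1+s)V_a .
\]
An eigenfunction with $|\lambda-1/h|\le h^{10}$ satisfies $\|H_1u\|=O(h^8)$. The mean density of eigenvalues of $H_s$ near $0$ is $N=\vol(M)/2\pi h$.

Up to $O(h^\infty)$, the covariance of the noise is
\begin{equation}\label{cov}
C(x,y)=\sum_aV_a(x)V_a(y)=\frac{c_*^2b^{-3}}{\rho_*(x)\rho_*(y)}\int k_z(x)k_z(y)\,dz .
\end{equation}
It is nonnegative, of size $O(1/b)$, and supported in $d(x,y)\lesssim b$. Its integral along a short geodesic ray from $x$ is $f(x)+O(b)$, where $f$ is a multiple of $\rho_*^{-3/2}$. We choose $c_*\asymp1$ so that $f$ has average $1$.

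We compress all operators to the span $\cH$ of the eigenfunctions of $g_*$ of frequency at most $2/h$. On states microlocalized near the unit cosphere bundle this changes the estimates of Section~\ref{s4} by $O(h^\infty)$, and we ignore the distinction there. Define $v_x\in\cH$ by $\langle v_x,u\rangle=\vol(M)^{1/2}u(x)$.

We write $X\prec Y$ if, for all $\delta,A>0$, we have $\|X\|\le N^\delta Y$ outside an event of probability $O(N^{-A})$. Between positive operators this refers to the order of quadratic forms. Our quantities have polynomially bounded moments and Lipschitz constants. So $\prec$ survives conditional expectations, and holds simultaneously in the energy and in points of $M$. The letters $c,C$ denote positive constants.

For $H=H_s$ and an energy $E$, usually suppressed, put
\[
G(\nu)=(H-E-i\nu)^{-1},\quad \Lambda=\Lambda_w=|G(w)|^{1/2},\quad n=Nw,\quad \|X\|_w=w\|\Lambda X\Lambda\| .
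\]
The norm $\|X\|_w$ increases with $w$. The kernel of $\im G(\nu)$ is the two-point function of a spectral window of length $\nu$. We say that the \emph{local law holds at $\nu$ with error $\gamma$} if
\begin{equation}\label{law}
\tr Q|G(\nu)|\prec N,\qquad \tr Q\im G(\nu)=\pi N\big(q_Q+O_\prec(\gamma)\big).
\end{equation}
Here either $Q=1$ and $q_Q=1$, or $Q=(v_x\pm v_y)(v_x\pm v_y)^T$ and $q_Q=2\pm2J_0(d(x,y)/h)$ with $d(x,y)\le h^{1-c}$.

We also need the two-point function of the noise:
\[
\cS(Y)=\sum_aV_aYV_a,\qquad W_a=\sqrt w\,\Lambda V_a\Lambda,\qquad \Phi(Y)=\sum_aW_aYW_a .
\]
We view $\Phi=\sum W_a\otimes W_a$ as a self-adjoint operator on $\cH\otimes\cH$, the space of matrices with the Hilbert--Schmidt norm. Write $V(\xi)=\sum\xi_aV_a$, and likewise $W(\xi)$. Replacing $V(\xi)$ by a GOE matrix with off-diagonal variance $1/\pi N$ replaces $\Phi$ by
\[
\Phi_0=|B\rangle\langle B|+O(1/n),\qquad B=(w/\pi N)^{1/2}\Lambda^2 .
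\]
We have $\|B\|\lesssim n^{-1/2}$, and the local law gives $\|B\|_\HS\asymp1$ and $\tr B\prec n^{1/2}$. For unit $\xi$,
\begin{equation}\label{weak}
\|W(\xi)\|^2\lesssim\|\Phi-\Phi_0\|+1/n,\qquad \|W(\xi)\|_\HS^2\le\|\Phi\|_\HS .
\end{equation}
For the first bound, test $\Phi$ on rank one projections. For the second, note that $\Phi$ has the same Hilbert--Schmidt norm as the Gram matrix $(\tr W_aW_{a'})$.

To \emph{center} the noise at scale $w$ is to subtract $\mu_a=\tr(V_a\Lambda^4)/\tr\Lambda^4$ from $V_a$, making $W_a$ orthogonal to $B$. Let $D_w$ be the value of $\|\Phi-\Phi_0\|_\HS$ after centering both our noise and the GOE. It is the distance from $\Phi-\Phi_0$ to the tensors $B\otimes X+X'\otimes B$.

\begin{lemma}\label{compare}
Suppose $\|\cS(\Lambda_w^2)\|_{wN^c}\prec1$. Let $\xi$ be standard Gaussian, $t\le w$, and $H'=H+\sqrt t\,V(\xi)$. Then $\Lambda_w^2\prec\Lambda_w'^2\prec\Lambda_w^2$.
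\end{lemma}

\begin{proof}
After replacing $w$ by $wN^\delta$, the noncommutative Khintchine inequality gives $\|\Lambda(H'-H)\Lambda\|\le1/2$ with overwhelming probability. By the Neumann series,
\[
\pm\im(G'(\nu)-G(\nu))\lesssim\Lambda^{-2}|G(\nu)|^2\qquad(\nu\ge w).
\]
Insert this in $\Lambda'^2\asymp\int_w^\infty\im G'(\nu)\,d\nu/\nu$ and in $\Lambda'^{-2}\asymp w+\int_w^{N^C}(1-\nu\im G'(\nu))\,d\nu$.
\end{proof}

\section{Outline of the proof}\label{s3}

Let $T=b^{-c}$, where $c$ is small in terms of the geometry, and let $w_0=T^{-1/4}$. The geometry enters through the following statement.

\begin{proposition}\label{initial}
There is $c_0>0$ such that for $0\le s\le1$, $|E|\le1$ and $w,\nu\in[w_0^2,w_0]$:
\begin{enumerate}
\item[(a)] the local law holds at $\nu$ with error $N^{-c_0}$;
\item[(b)] $\|\cS(|G(\nu)|)\|\prec1$ and $\|w\Lambda(\cS(G(\nu))-i)\Lambda\|_\HS\prec N^{-c_0}\sqrt n$;
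\item[(c)] $\|\Phi-\Phi_0\|\prec N^{-c_0}$ and $\|\Phi\|_\HS\prec N^{-c_0}n$;
\item[(d)] $\E'\im G(\nu)\prec\E'|G(w)|$, where $\E'$ averages the noise added during $[s-w,s]$.
\end{enumerate}
\end{proposition}

The noise has only $N^{O(\kappa)}$ parameters. However, each short interval of Brownian time supplies a fresh copy of them. Each copy lets us shorten the window by a fixed power of $N$, while the errors grow by only $N^{o(1)}$. After boundedly many steps we obtain the following.

\begin{proposition}\label{final}
For each small $\beta>0$ there is $c>0$ such that the following holds for $w=N^{\beta-1}$, $s\ge1/2$ and $|E|\le1/2$. The local law holds at all $\nu\in[wN^{-c},w_0]$ with error $N^{-c}$. The centering satisfies $|\mu|\prec1$, and for the centered noise
\[
D_w\prec n^{-100},\qquad\|\cS(\Lambda^2)\|_w\prec1,\qquad\|\cS(G(w))-i\|_w\prec N^{-c}.
\]
\end{proposition}

At this point the noise in the window can be coupled with a GOE matrix.

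\section{Input from semiclassics}\label{s4}

This section proves Proposition~\ref{initial}. We take $E=0$, since a bounded shift amounts to changing $h$. Write $U(t)=e^{-itH}$, and fix $\sigma_0$ small compared with the injectivity radius. Fix an even $\theta\ge0$, positive on $[-1,1]$, with $\theta(0)=1$ and $\hat\theta\in C_c^\infty(-\sigma_0,\sigma_0)$.

We use the standard calculus with symbols in $S_\delta$, $\delta<1/2$ \cite{Zw}. The operator $H$ is $1-2h\mathcal V_s=1+O_\prec(h^{9/10})$ times the operator $(-h^2\Delta-1)/2h$ of a nearby metric. So H\"ormander's short-time parametrix \cite{Ho} applies to it, as does Sogge's estimate \cite{So}
\begin{equation}\label{ball}
\|1_{B_{Cb}(z)}1_{[E'-1,E'+1]}(H)\|^2\lesssim b\qquad(|E'|\le1/b).
\end{equation}

\subsection{Pairs of geodesics}
Let $\ell=c\log(1/b)$, with $c$ so small that expansion and volume growth over time $4\ell$ are at most $b^{-1/100}$. Let $\tau=C\ell$, with $C$ so large that contraction over time $\tau$ gains a factor $b$. The exponent of $T$ is chosen after these constants.

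Consider families $\Gamma$ of $m$ geodesic segments with prescribed endpoints and lengths between $\ell$ and $O(T)$. Let $J_\Gamma$ be the product of the final values of their Jacobi fields with initial data $(0,1)$. Let $m_\Gamma$ be arclength on $\Gamma$ divided by $\rho_*$. Write $\Gamma\sim\Gamma'$ if $\|K_b(m_\Gamma-m_{\Gamma'})\|_2\le b^3$.

Call two times on $\Gamma$ distinct if they lie on different segments or are at least $\sigma_0$ apart. Compare tangent vectors up to sign, and fix a ball of radius $O(b)$.
\begin{itemize}
\item A time is \emph{recurrent} if its tangent is within $b^{1/10}$ of the tangent at a distinct time.
\item A time is \emph{late} if its tangent is within $b^{1/30}$ of the tangent at a distinct earlier time, or if its position lies in the fixed ball.
\end{itemize}
Let $e=e(\Gamma)$ be the largest size of a $\tau$-separated set of late times.

\begin{lemma}\label{count}
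The recurrent times are covered by $C(e+m)$ intervals of length $\ell$. If $\Gamma\sim\Gamma'$, each tangent of $\Gamma'$ is within $b^{1/3}$ of a tangent of $\Gamma$. Moreover $\Gamma'$ splits into $C(e+m)$ pieces, each of which has length at most $\ell$ or follows an arc of $\Gamma$ within $b^{1/4}$. Finally,
\begin{equation}\label{pairs}
\sum_{\Gamma\sim\Gamma',\ e(\Gamma)\ge j}(J_\Gamma J_{\Gamma'})^{-1/2}\le T^{Cm}b^{c(j-2m)_+}
\end{equation}
for small $h$. The constants $c,C$ do not depend on $m$ or on the constant in $O(T)$.
\end{lemma}

\begin{proof}
Cover the late times by $Ce$ intervals of length $\ell$. A recurrent time that is not late has a late partner. If two $4\ell$-separated recurrent times have partners in the same interval, then one of the two is within $2\ell$ of a late time or of an endpoint. This proves the first claim.

If $\Gamma\sim\Gamma'$, then $\Gamma'$ lies within $O(b)$ of $\Gamma$. On an arc of $\Gamma'$ of length $cb^{1/3}$, the strands of $\Gamma$ crossing at an angle above $cb^{1/3}$ cover a length only $O(mTb^{2/3})$. This proves the claim about tangents.

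Cut $\Gamma'$ into steps of length $\ell$. Each step follows, within $b^{1/4}$, the geodesic through a tangent of $\Gamma$. Call the step free if that arc contains a recurrent time or an endpoint of $\Gamma$. Consecutive steps that are not free follow a single arc of $\Gamma$.

Let $\mathcal B\subset\Gamma$ be the $2\ell$-neighborhood, in time, of the recurrent times and endpoints. Apart from first and last steps, a free step and its predecessor together spend time at least $\ell/2$ within $b^{1/4}$ of $\mathcal B$. By $\Gamma\sim\Gamma'$, the total time that $\Gamma'$ spends there is at most $O(1)$ plus $C$ times the time that $\Gamma$ spends within $2b^{1/4}$ of $\mathcal B$. The latter is at most $|\mathcal B|+O(1)$, because nearly parallel passages are recurrent and the others contribute $O(m^2T^2b^{1/4-1/10})$. So there are at most $C(e+m)$ free steps.

The homotopy classes of $\Gamma'$ are determined by the starting positions on $\Gamma$, the directions and the lengths of its pieces, to a small fixed accuracy. Hence $\Gamma$ has at most $T^{C(e+m)}$ partners. By Cauchy--Schwarz, (\ref{pairs}) now follows from
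\[
\sum_{e(\Gamma)\ge j}J_\Gamma^{-1}\le T^{Cm}(T^Cb^{1/30})^{(j-2m)_+}.
\]

To prove this, sum over one segment at a time, with the earlier ones fixed. To a segment $\gamma$ attach an interval of initial directions of length $c/J_\gamma$. These intervals overlap $O(T)$ times, and their geodesics stay within $b$ of $\gamma$ until the last $\tau$ units of time. So it suffices to bound probabilities for a uniformly random initial direction.

Fix a time $t\ge1$, and condition on an interval of directions whose wave front at time $t$ has a small fixed length. This determines the path up to time $t-\tau$ within $b$. On this interval the point at time $t$ moves at speed $J(t)$, with bounded distortion. An earlier strand moves at speed $0$ or $J(t')\le(1-c)J(t)$. There are $O(mT)$ such strands, so the conditional probability of a late time in $[t,t+1]$ is $O(mTb^{1/30})$. Multiply these bounds, discarding the first and last late time on each segment, and sum over the integer parts of the late times.
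\end{proof}

\subsection{Waves on the universal cover}
Write $\mathcal V_s=(s_*-1+s)^{1/2}V(\xi)$. On the universal cover, let $\varphi$ be the distance from a lift of $y$. Let $J$ be the Jacobi field along the ray from this lift, and $I$ the integral of $\mathcal V_s$ along it. A \emph{wave} is a function
\[
J^{-1/2}e^{i\varphi/h-iI}a
\]
supported in $\sigma_0\le\varphi\le O(T)$, where $a$ is entire in $\xi$ and
\[
|\partial^\alpha a|\lesssim h^{-5\delta_0|\alpha|}(1+h^{\delta_0}|\xi|)^{C_\alpha}\qquad\text{for }|\im\xi|\le2/b .
\]

By the short-time parametrix, a smooth average of $U(t)\delta_y$ over $t\asymp\sigma_0$ is $h^{-1/2}$ times a wave. On amplitudes, $H$ acts as $-i\partial_\varphi+hP$ with $P$ of second order. Each derivative of $\nabla\varphi$, $\log J$ or $I$ costs at most $h^{-3\delta_0}$. Indeed, differentiating the Riccati equation along a ray gives linear equations with decaying homogeneous solutions, and the backward flow along rays contracts.

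We may therefore solve the transport equations to any fixed order for times $O(T)$. Thus $U(t)$ maps a wave to a wave, moving its support along rays at unit speed. Boundedly many backward steps of bounded length are also allowed, away from the source. By stationary phase, an operator with symbol in $S_\kappa$ maps a wave to a wave supported where the ray meets the support of the symbol.

In both cases the error on $M$ is $h^A$, with $A$ arbitrary, times an integral of bounded operators applied to projections of waves. The same holds on $M\times M$, with either sign of the phase in the second variable.

Project a wave supported in $\varphi\ge\ell$ to $M$, and expand the $2m$-th moment of its absolute value at a point as a sum over pairs $\Gamma,\Gamma'$. If $\Gamma\not\sim\Gamma'$, the linear form $\xi\mapsto I_\Gamma-I_{\Gamma'}$ has norm at least $cb^{-3/2}$. Shifting the Gaussian contour by $1/b$ then gains $\exp(-cb^{-5/2})$, which beats the number $e^{O(mT)}$ of terms. So the moment is bounded by a constant times the sum (\ref{pairs}), up to $O(h^\infty)$. In particular, the errors just described are negligible.

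Split $G(\nu)=i\int_0^\infty e^{-\nu t}U(t)\,dt$ smoothly at $t\asymp\sigma_0$ as $G_{\rm near}+G_{\rm far}$. Times beyond $T$ are negligible. Using (\ref{pairs}) with $j=0$, and counting lengths below $\ell$ trivially, we get
\begin{equation}\label{far}
G_{\rm far}(x,y)\prec N^{1/2}b^{-1/10}.
\end{equation}
Together with the local Weyl law for $G_{\rm near}$, this proves Proposition~\ref{initial}(a).

Since $C(x,y)\ge0$, the noise added during $[s-w,s]$ contributes a variance at least $cwt$ to $I$ on a ray of length $t$. For $t\ge N^\delta/w$, a contour shift in this noise shows that $\E'$ multiplies each amplitude by $O(h^\infty)$. By (\ref{pairs}), $\E'U(t)\theta(H)$ is then negligible. The rest of $\im G(\nu)$ is a function of $H$ bounded by $CN^\delta|G(w)|$. This proves (d).

\subsection{Repeated visits}
Identify an operator $Y$ with its kernel, reversing the sign of the second frequency variable. Let $H_1,H_2$ be left and right multiplication by $H$. With $\phi^\sigma$ the geodesic flow, consider the Lagrangian
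\[
\cL=\{(\phi^\sigma q,q):q\in S^*M,\ |\sigma|<6\sigma_0\}.
\]
Let $\cL'$ be its image under reversal of the second point. Near $\cL$, let $v\in\R^2$ be the transverse separation of the two geodesics, homogeneous of degree zero. Define $v'$ near $\cL'$ in the same way.

Put $b_1=b^{1/8}$. Let $\mathcal A$ quantize a cutoff equal to $1$ on the sets $b_1/2\le|v|\le3b_1$ and $|v'|\le3b_1$, for $|\sigma|\le5\sigma_0$ and energies near $1$. We take its support in slightly larger sets of the same kind.

\begin{lemma}\label{accretive}
If $X=X_1+X_2$, $\re X\ge-a$, $\|X_1\|\le a$ and $\|X_2^k\|\le a^k$, then $\|X\|\le C_ka$.
\end{lemma}

\begin{proof}
The operator $Z=X_2+2a$ is accretive. Kato's inequality $\|Zu\|^2\le2\|u\|\|Z^2u\|$ \cite{Ka} gives $\|Z\|^k\le C_k\|Z^k\|\le C_k'a(\|Z\|+a)^{k-1}$.
\end{proof}

\begin{lemma}\label{visits}
For $w\in[w_0^2,w_0]$ we have $\|1_{B_{Cb}(z)}\Lambda\|^2\prec b$. If $Y=\Lambda Y_0\Lambda$, with $\|Y_0\|_\HS\le1$ and both energies in $[-1,1]$, then $\|\mathcal AY\|_\HS^2\prec w^{-1+c}$.
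\end{lemma}

\begin{proof}
We first claim that, for a fixed large $k$, a product of $k$ factors
\[
\mathcal A\,\big(\theta(H)U(t_i)\otimes\theta(H)U(\pm t_i')\big)\mathcal A^*,\qquad t_i,t_i'\in[0,T],\quad\max(t_i,t_i')\ge2\tau,
\]
all with the same sign, is $O_\prec(T^{-2k}N^{-10})$. Multiply by a unitary propagator so that all paths have length at least $T$, and expand the $2m$-th moment of the kernel. One of the two particles has at least $k/2$ long gaps. So $m$ segments of $\Gamma$ each make about $k/2$ visits, $\tau$-separated, to the support of $\mathcal A$ together with a companion segment.

For the sign $+$ the companion belongs to $\Gamma$, so every visit is recurrent. For the sign $-$ it belongs to $\Gamma'$, and hence lies within $b^{1/3}\ll b_1$ of $\Gamma$. The support of $\mathcal A$ avoids $\cL$. So at a visit that is not recurrent, the companion runs backward along the visiting segment itself.

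Away from endpoints, each piece of $\Gamma'$ accounts for at most one such visit. For a long piece this is because visit times increase along both segments. For a short piece, two such visits would be recurrent. Lemma~\ref{count} therefore gives $e(\Gamma)\ge ckm-Cm$, and the claim follows from (\ref{pairs}).

The same claim holds for products of factors $\chi\theta(H)U(t_i)\chi$ with $t_i\ge2\tau$, where $\chi$ is a cutoff to the ball. There every visit is late by definition. Apply Lemma~\ref{accretive} to the accretive operator $\chi(\nu+iH)^{-1}\theta(H)\chi$, with $X_1$ the contribution of times below $2\tau$. By (\ref{ball}), $\|X_1\|\lesssim\tau b$. Sum real parts over dyadic $\nu\in[w,1]$, and use (\ref{ball}) for $|H|\ge1$. This gives the first assertion.

For the second, let $\alpha=(1+c)/2$ and $F=(w+iH)^{-\alpha}\theta(H)$, whose first factor has time kernel proportional to $t^{\alpha-1}e^{-wt}$. Put
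\[
X_+=\mathcal A(F\otimes F)\mathcal A^*,\quad X_-=\mathcal A(F\otimes F^*)\mathcal A^*,\quad X_0=\mathcal A(|F|\otimes|F|)\mathcal A^* .
\]
The argument of $F$ is at most $\alpha\pi/2$ in absolute value. Hence $\re X_\pm\ge-2cX_0$ and $\re(X_++X_-)\ge X_0/2$. By the claim and Lemma~\ref{accretive}, $\|X_\pm\|\le C_k(\tau^2+c\|X_0\|)$ with overwhelming probability. Choosing $c$ small in terms of $k$ gives $X_0\prec1$. Finally, $\Lambda^2\lesssim w^{\alpha-1}|F|$ on $[-1,1]$.
\end{proof}

By (\ref{cov}), the first assertion gives $\|\cS(|G(\nu)|)\|\prec1$, which is the first half of (b).

\subsection{Kernels concentrated on $\cL$}
The next lemma is deterministic. In it, $H$ may be taken to be the Laplace operator of the nearby metric. Let $Y_*=h^{1/2}\theta_0(H)$, where $\hat\theta_0\in C_c^\infty(-6\sigma_0,6\sigma_0)$ equals $1$ on $[-5\sigma_0,5\sigma_0]$. This is a Lagrangian state on $\cL$ of norm $\asymp1$. On $|\sigma|<5\sigma_0$ its symbol does not vanish, and $H_jY_*=O(h^\infty)$ microlocally.

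\begin{lemma}\label{unique}
Let $F$ be polynomially bounded and microlocalized within $O(b_1)$ of $\cL$. Suppose that $H_1F$ and $H_2F$ are $O(\epsilon)$ microlocally on $|\sigma|<4\sigma_0$, where $\epsilon\ge h$. Then there is a scalar $\alpha$ such that $F=\alpha Y_*+O(h^{-\delta}\epsilon)$ microlocally on $|\sigma|<2\sigma_0$, for every $\delta>0$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff near $\cL$ whose restriction to $\cL$ depends only on $\sigma$, equals $1$ for $|\sigma|\le2\sigma_0$, and is supported in $|\sigma|<3\sigma_0$. Subtract a multiple of $Y_*$ from $F$ so that $Z=\Op(\chi)F$ is orthogonal to $\Op(\chi)Y_*$.

If the lemma fails, then along a sequence we may normalize $\|Z\|=1$ and $\epsilon\le h^\delta$, with $h^\delta\ge b_1$. Propagation along $H_1$ shows that $F=O(1)$ microlocally on compact parts of $|\sigma|<4\sigma_0$. Since $\chi|_\cL$ is invariant under $\phi^t\times\phi^t$,
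\begin{equation}\label{Z}
\|H_jZ\|\lesssim1,\qquad\|(H_1-H_2)Z\|\lesssim h^\delta .
\end{equation}

For a finite family $\mathbf A$ of self-adjoint operators, put
\[
\mathcal K_{\mathbf A}(\varrho)=\inf_{Z'}\big(\|Z-Z'\|+\varrho\|\mathbf AZ'\|\big).
\]
The choice $Z'=S_{\mathbf A}Z$, where $S_{\mathbf A}=(1+\varrho^2\sum A_j^2)^{-1}$, is optimal within an absolute factor. Suppose that the single and double commutators of two families $\mathbf A,\mathbf A'$ are dominated by the union of the families and the identity. Then, for small $\varrho$,
\begin{equation}\label{union}
\mathcal K_{\mathbf A\cup\mathbf A'}(\varrho)\le C_0\big(\mathcal K_{\mathbf A}(\varrho)+\mathcal K_{\mathbf A'}(\varrho)\big)+O(\varrho),
\end{equation}
with $C_0$ absolute. To see this, take $Z'=S_{\mathbf A'}S_{\mathbf A}Z$. The resolvent identity gives
\[
\|[A_j,S_{\mathbf A'}]S_{\mathbf A}Z\|\lesssim\varrho(\|\mathbf AZ'\|+\|\mathbf A'Z'\|+1),
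\]
which can be absorbed.

Let $a_1,\dots,a_4$ be defining functions of $\cL$, namely $v$ and the two energies. Let $\mathbf A=(h^{-1}\Op(\tilde\chi a_j))_j$, where $\tilde\chi$ is a cutoff larger than $\chi$. Fix a large $t$. Let $\mathbf A^\pm$ be the families with symbols $\chi_t\cdot a_j\circ(\phi^{\pm t}\times\phi^{\pm t})$. Here $\chi_t=1$ near $\cL\cap\operatorname{supp}\chi$, and its support is a neighborhood that is small in terms of $t$. Egorov's theorem and (\ref{Z}) give
\[
\mathcal K_{\mathbf A^\pm}(\varrho)\le2\mathcal K_{\mathbf A}(\varrho)+C_t(\varrho+h^\delta).
\]
For any fixed multiple of the two energy operators, cut off by $\chi_t$, (\ref{Z}) gives $\mathcal K(\varrho)=O(\varrho)$. The symbols $\chi_ta$ with $a|_\cL=0$ are closed under Poisson brackets, so (\ref{union}) applies to these three families.

By hyperbolicity, each $a_j$ is, near $\cL$, a combination of the functions $a_i\circ(\phi^{\pm t}\times\phi^{\pm t})$ with coefficients $O(e^{-ct})$, and of the energies with coefficients $O_t(1)$. Applying $\Op(\chi_t)$ to the common approximant, we obtain
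\[
\mathcal K_{\mathbf A}(e^{ct}\varrho)\le C_1\mathcal K_{\mathbf A}(\varrho)+C_t(\varrho+h^\delta),
\]
with $C_1$ independent of $t$. The localization of $F$ gives $\mathcal K_{\mathbf A}(h)\lesssim h^\delta$. Take $t$ large in terms of $\delta$ and iterate, at most $\log(1/h)/ct$ times. The result is $\mathcal K_{\mathbf A}(\varrho)\lesssim\varrho+h^{\delta/2}$. Thus $Z=Z'+o(1)$ with $\|\mathbf AZ'\|=O(1)$.

Pass to a subsequence along which the metrics converge in $C^{k_0-1}$. Locally, conjugate $\cL$ to the zero section by a Fourier integral operator. Then $Z'$ becomes bounded in $H^1$, so along a further subsequence $Z$ converges strongly. Divide the limit by the symbol of $\Op(\chi)Y_*$. This gives a nonzero, locally square integrable function on $\cL\cap\{\chi\ne0\}$, and the equations for $F$ make it invariant under both flows. By ergodicity of the geodesic flow it is constant. This contradicts the orthogonality.
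\end{proof}

\subsection{End of the proof of Proposition~\ref{initial}}
We have $\Phi=\mathcal R^*\mathcal R$, where $\mathcal RY_0$ is the kernel of $Y=\Lambda Y_0\Lambda$ multiplied by $(wC(x,y))^{1/2}$. Take $\|Y_0\|_\HS=1$. If one of the two energies exceeds $\sqrt w$, the ball estimate of Lemma~\ref{visits} in the other variable gives $\|\mathcal RY_0\|^2\prec\sqrt w$.

Suppose then that both energies are at most $\sqrt w$, and put $\epsilon=w^{(c-1)/2}$. We have $\|Y\|_\HS\le1/w$, $\|H_jY\|_\HS\le\epsilon$ and $\|\mathcal AY\|_\HS\prec\epsilon$. Cut $Y$ off microlocally to $|v|\le2b_1$. On $|\sigma|<4\sigma_0$ the commutators of this cutoff with $H_j$ are bounded, and are microlocalized where $\mathcal A=1$. By Lemma~\ref{unique}, $Y-\alpha Y_*=O_\prec(\epsilon)$ microlocally where $|\sigma|<2\sigma_0$ and either $|v|<b_1$ or $|v'|<b_1$.

On these two regions we use the following consequence of (\ref{ball}):
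\[
\|1_{d(x,y)\lesssim b}\Psi\|^2\lesssim b(\|\Psi\|^2+\|H_1\Psi\|^2).
\]
Elsewhere on the support of $C$, the two geodesics cross at an angle at least $cb_1$. The pairs of short times at which they are $O(b)$ apart then have measure $O(b^2/b_1)$. By Egorov's theorem and the Sobolev inequality in the two times, this region contributes $O(wb/b_1)\|Y\|_\HS^2$ to $\|\mathcal RY_0\|^2$. Altogether,
\begin{equation}\label{rankone}
\mathcal RY_0=\alpha\sqrt w\,C^{1/2}Y_*+O_\prec(w^{c/2}).
\end{equation}

Pair $Y$ with $\theta(H)$ and with $f\theta(H)$, which are Lagrangian states on $\cL$ of norm $O(\sqrt N)$. This gives, for a constant $c'\asymp1$,
\begin{equation}\label{traces}
\alpha=c'N^{-1/2}\tr Y+O_\prec(\epsilon),\qquad\tr((f-1)Y)\prec\sqrt N\epsilon .
\end{equation}
Since $\tr Y=\langle\Lambda^2,Y_0\rangle$, we conclude that $\Phi=\alpha_0|B\rangle\langle B|+O_\prec(w^c)$ for a scalar $\alpha_0=O(1)$ and a new $c$.

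We next bound $w\Lambda(\cS(G(\nu))-i)\Lambda$ in Hilbert--Schmidt norm, in four parts.
\begin{itemize}
\item Energies $|H|\ge1$ contribute $O_\prec(\sqrt{nw})$, because $\cS(G)\prec1$.
\item On $|H|\le1$, Egorov's theorem gives $\cS(G_{\rm near})=if+O(b)$.
\item By (\ref{traces}) and duality, $\|w\Lambda(f-1)\Lambda\|_\HS\prec w^c\sqrt n$. Energies above $\sqrt w$ are bounded trivially here.
\item By (\ref{far}) and $\mathcal R\prec1$, the far part contributes $O_\prec(\sqrt w\,\|C^{1/2}G_{\rm far}\|_2)=O_\prec(b^{2/5}\sqrt n)$.
\end{itemize}
This proves (b). Taking $\nu=w$, it also gives
\[
\langle\Lambda^2,\Phi\Lambda^2\rangle=\tr\big(\Lambda^4\cS(\im G(w))\big)=(1+O_\prec(N^{-c}))\tr\Lambda^4 .
\]
With (a), this shows $\alpha_0=1+O_\prec(N^{-c})$. Finally $\Phi\ge0$, so
\[
\|\Phi\|_\HS^2\prec\tr\Phi=w\iint C(x,y)\Lambda^2(x,x)\Lambda^2(y,y)\prec wbN^2=n^2b/w .
\]
This proves (c). \qed

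\section{Khintchine bound}\label{s5}

In this section $H$ is fixed and the noise may be centered or not. Let $\varepsilon=N^{-c}$, and assume
\begin{equation}\label{hyp}
\|\Phi-\Phi_0\|\prec\varepsilon,\quad\|\Phi\|_\HS\prec\varepsilon^{10}n,\quad n\ge\varepsilon^{-10},\quad\|\cS(\Lambda^2)\|_{wN^{c'}}\prec1,
\end{equation}
together with the local law at $w$. Let $L$ be a power of $N$ whose exponent is small in terms of $c$.

Primes refer to $H'=H+\sqrt w\,V(\xi)$. For $w/L^3\le\nu\le w$ put $R=R(\nu)=\Lambda^{-1}G'(\nu)\Lambda^{-1}$. Then $\partial_aR=-RW_aR$, and $R\prec w/\nu$ by Lemma~\ref{compare}. Let $P_k$ be the Ornstein--Uhlenbeck operator at time $k$. It averages the last $(1-e^{-2k})w$ units of Brownian time. Let $\tr_1$ be the partial trace over $\cH$. All auxiliary dimensions are at most $N^C$.

\begin{lemma}\label{chaos}
There are $J$ and $c_1,\dots,c_J$, depending only on $c$, with the following property. Let $A$ be a fixed map into $\cH\otimes\mathbb C^{d}$ with $\|A\|\prec1$ and $\|\tr_1AA^*\|\prec\varepsilon^{1/2}n$. Then $F=A^*(R\otimes1)A$ satisfies
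\[
F=\sum_{k=1}^Jc_kP_kF+O_\prec(\varepsilon^{1/5}).
\]
\end{lemma}

\begin{proof}
The function $\prod_{j=0}^{J-1}(1-e^jP_1)F$ has no Hermite components of degree below $J$. Apply Pisier's inequality $\|F-\E F\|_{L^p}\le\frac\pi2\|\nabla F\cdot\zeta\|_{L^p}$ \cite{Pi} to it $J$ times. It remains to bound $\nabla^JF(\zeta^1,\dots,\zeta^J)$ for independent Gaussian vectors $\zeta^i$.

Fix $\xi$. This derivative is a sum of $J!$ decoupled chaoses with coefficients $A^*(X_a\otimes1)A$, where $X_a=RW_{a_1}R\cdots W_{a_J}R$. The iterated noncommutative Khintchine inequality \cite{HP,BLNH} bounds their moments by $C(\log N)^{J/2}$ times the largest norm of a \emph{flattening}. A flattening is the block matrix obtained by declaring each $a_i$ to be an input or an output index.

Take $j$ large in terms of $c$, and $J=2j^2$. Each pattern of inputs and outputs has at least $2j$ alternations, or a constant run of length $j$. We may assume $L^{CJ}\le\varepsilon^{-1/20}$. Write $\Phi=|B\rangle\langle B|+\mathcal E$, so that $\mathcal E\prec\varepsilon$.

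\emph{Many alternations.} Write $o$ and $i$ for the output and input indices. The fourth power of the Schatten $4$-norm of the flattening of $(X_a)$ is
\[
\sum\tr X_{o,i}^*X_{o,i'}X_{o',i'}^*X_{o',i}.
\]
This is a matrix element, between vectors of norm $\dim\cH$, of a product of operators on $\cH^{\otimes4}$. An output position contributes $\Phi_{12}\Phi_{34}$, an input position contributes $\Phi_{14}\Phi_{23}$, and between them stands $\bar R\otimes R\otimes\bar R\otimes R$. At an alternation, the rank one parts meet in a trace of four factors $B$ and four resolvents, which is $O_\prec(L^C/n)$. So each of $j$ disjoint alternations gains $L^C\varepsilon$, and the flattening is $O_\prec(N^{-1})$.

\emph{A long run.} Taking adjoints if necessary, we may suppose that the run consists of outputs. Since $\sum W_a^2\prec1$, the factors to its right have norm $O_\prec(L^{CJ})$. Let $A_1^*$ be the flattened product to its left, including $A^*$, and let $Z=A_1A_1^*$.

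We claim that $\|\tr_1Z\|\prec L^{CJ}\varepsilon^{1/2}n$. Remove the factors one at a time, using $\|\tr_1(XZ)\|\le\|X\|\|\tr_1Z\|$ for $Z\ge0$. For an output factor take $X=\sum W_a^2$. For an input factor, note that $U=\sum W_a\otimes u_a$ satisfies $UU^*\le\|\sum W_a^2\|\,1\otimes\sum u_au_a^*$ for any vectors $u_a$. This proves the claim.

The squared norm of $A_1^*$ times the run is the norm of the image of $Z$ under $j$ maps $Y\mapsto\Phi(R^*YR)$ acting on the factor $\cH$. Expand according to the first occurrence of $|B\rangle\langle B|$. The term with only $\mathcal E$'s is $O_\prec(N^{-2})$, by the Hilbert--Schmidt bound. Both $\Phi$ and $|B\rangle\langle B|$ are $O_\prec(1)$ as maps in the operator norm. So each other term is
\[
O_\prec\big(L^{CJ}\|B\|^2\|\tr_1Z\|\big)=O_\prec(L^{CJ}\varepsilon^{1/2}).\qedhere
\]
\end{proof}

\begin{lemma}\label{freeze}
If $\|\cS(G'(\nu))\|_w\prec K$ with $K\ge1$, then $\cS(G'(\nu))$ differs from its average over the last $w/L$ units of Brownian time by $O_\prec(KL^{-1/2})$ in $\|\cdot\|_w$.
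\end{lemma}

\begin{proof}
Apply Lemma~\ref{chaos} to $F=\Phi(R)$, with $A=\sum W_a\otimes e_a$. Here $\tr_1AA^*$ is the Gram matrix, which is bounded by (\ref{weak}). For $k\ge1$, Mehler's formula expresses $\partial_aP_kF$ as a bounded multiple of $\E[F\xi_a']$. By Bessel's inequality, the row and the column formed by these matrices have norm $O_\prec(K)$. The inequalities of Pisier and Khintchine now bound the fluctuation of $P_kF$ by $O_\prec(KL^{-1/2})$.
\end{proof}

\begin{lemma}\label{compress}
Let $w/L\le w'\le w$ and $S=\Lambda^{-1}|G'(w')|\Lambda^{-1}$. Suppose $P_k\im R(\nu)\prec1$ for $1\le k\le J$ and $w'\le\nu\le w$. If $Y$ is a fixed self-adjoint operator on $\cH\otimes\mathbb C^d$ with $Y\prec1$ and $\tr_1Y^2\prec\varepsilon n$, then $(S^{1/2}\otimes1)|Y|(S^{1/2}\otimes1)\prec1$.
\end{lemma}

\begin{proof}
Let $A$ be the spectral projection onto $|Y|>1/L$. Then $|Y|\prec1/L+A$ and $\tr_1A\prec L^2\varepsilon n$. We have $S\prec L$, and also $S\prec1+\sum\im R(\nu)$, summed over dyadic $\nu\in[w',w]$. Lemma~\ref{chaos} gives $A(S\otimes1)A\prec1$.
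\end{proof}

\section{Shrinking the window}\label{s6}

We now prove Proposition~\ref{final}. Fix $\varepsilon=N^{-c}$ with $\varepsilon^{10}\ge N^{-c_0}$, and $L$ as in Section~\ref{s5}, with $L^3\le1/w_0$. Let $K\le L^{1/1000}$ be a positive power of $N$. Put $\gamma=L^{-1/4}$ and $\eta=w/L$. Let $\mathcal P(w)$ be the following assertion about the noise centered at scale $w$:
\begin{enumerate}
\item[(A)] $\|\Phi-\Phi_0\|\prec\varepsilon$ and $|\mu|\prec1$;
\item[(B)] $D_w\prec\varepsilon^{10}n$;
\item[(C)] $\|\cS(|G(\eta)|)\|_{Kw}\prec1$;
\item[(D)] $\|\cS(G(\nu))-i\|_w\prec\gamma$ for $\eta\le\nu\le2w$;
\item[(E)] the local law holds with error $\gamma$ for $\eta\le\nu\le w_0$.
\end{enumerate}
It is asserted for each $s\ge o(1)$ and all $|E|\le1-o(1)$. These ranges shrink by a negative power of $N$ at each step. By the gradient estimate for harmonic functions, (E) implies
\begin{equation}\label{flat}
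\tr G(\nu)^2\prec\gamma N/\nu\qquad(2\eta\le\nu\le2w).
\end{equation}
We will prove $\mathcal P(w_0/L^2)$, and then that $\mathcal P(w)$ implies $\mathcal P(w/K)$ as long as $n/K\ge\varepsilon^{-10}$.

\subsection{Centering}
In each step we condition on $H=H_{s-w}$ and use its centering $\mu=\mu(E)$ for the subsequent noise. This moves the energy from $E$ to $E+\sqrt w\,\mu(E)\cdot\xi$. That map is continuous and moves points by $O_\prec(\sqrt w)$, so its image contains a slightly smaller interval. Conclusions for a fine net of $E$ therefore give conclusions at all energies in that interval.

Let $\mu'$ be the centering of an intermediate or final operator, at a scale between $\eta$ and $w$. By Cauchy--Schwarz, (\ref{weak}) and Lemma~\ref{compare},
\[
|\mu'-\mu|\prec L^C\varepsilon^5\sqrt w .
\]
Passing between $\mu$ and $\mu'$ thus changes the quantities in (A), (C) and (D) by $O_\prec(L^C\varepsilon^5)$. We do so without comment. At the initial scales the same applies to $\mu=0$.

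\subsection{The first step}
Only (D) is missing from Proposition~\ref{initial}. Let $X=\cS(G(\nu))-i$ and $w_1=w_0/L$. By Lemma~\ref{freeze} at scale $w_0$, $X$ is within $O_\prec(L^{-1/2})$ of its conditional expectation $\bar X$ at time $s-w_1$, in the norm $\|\cdot\|_{w_0}$.

Condition at that time, and form $Y=w_1\Lambda_{w_1}\bar X\Lambda_{w_1}$. By Proposition~\ref{initial}(b), $Y\prec1$ and $\|Y\|_\HS^2\prec\varepsilon Nw_1$. By Proposition~\ref{initial}(d), Lemma~\ref{compress} applies to the real and imaginary parts of $Y$, with $w=w_1$ and $w'=w_1/L$. It gives $\|\bar X\|_{w'}\prec1/L$ in the weights of $H_s$. This proves $\mathcal P(w_0/L^2)$.

\subsection{Propagating (C), (D) and (E)}
Let $\eta/K\le\nu\le\eta$. By (C) and positivity, $\|\cS(G(\nu))\|_w\prec K$. Lemma~\ref{freeze}, with $L/2$ in place of $L$, gives
\begin{equation}\label{conc}
\|\cS(G(\nu))-\cS(\bar G)\|_w\prec KL^{-1/2},
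\end{equation}
where $\bar G=\E'G(\nu)$ is the average over the last $t=2\eta$ units of time.

Let $H^\circ=H_{s-t}-E$, $\Lambda_\circ=|H^\circ-it|^{-1/2}$ and $G^\circ=(H^\circ-i\nu-it)^{-1}$. Gaussian integration by parts gives
\begin{equation}\label{ibp}
(H^\circ-i\nu-it)\bar G=1+t\,\E'\big[(\cS(G)-i)G\big].
\end{equation}
Put $R^\circ=\Lambda_\circ^{-1}G^\circ\Lambda_\circ^{-1}=O(1)$ and $X=t\Lambda_\circ(\cS(\bar G)-i)\Lambda_\circ$. As long as $\|X\|$ is small, (\ref{conc}) and (\ref{ibp}) yield
\begin{equation}\label{mean}
\Lambda_\circ^{-1}(\bar G-G^\circ)\Lambda_\circ^{-1}=R^\circ XR^\circ+O_\prec(\|X\|^2+K^2L^{-1/2}).
\end{equation}
Apply $\Phi^\circ$, the map $\Phi$ for $H^\circ$ at scale $t$. By (C) and (D),
\[
X=\mathcal JX+O_\prec(\gamma+\|X\|^2),\qquad\mathcal JX=\Phi^\circ(R^\circ XR^\circ).
\]

In the operator norm, $\mathcal J\prec1$ by (C). In the Hilbert--Schmidt norm, (A) shows that $\mathcal J$ is within $O_\prec(L\varepsilon)$ of a bounded rank one map. The eigenvalue of that map is $t\tr(G^\circ)^2/\pi N$, which is $O_\prec(\gamma)$ by (\ref{flat}). So $\mathcal J^2\prec\gamma$ in the Hilbert--Schmidt norm. Since the dimension is polynomial, a fixed power of $\mathcal J$ is then small in the operator norm too. Hence $(1-\mathcal J)^{-1}\prec1$.

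At $\nu=\eta$ we have $X\prec\gamma$ by (D). By continuity in $\nu$, this holds throughout the range, and so (\ref{mean}) is $O_\prec(\gamma)$. Then (C) gives $\|\cS(\bar G-G^\circ)\|_w\prec\gamma$. Together with (\ref{conc}), this extends (D) down to $\eta/K$, still in the norm $\|\cdot\|_w$. Summing imaginary parts over dyadic $\nu$ gives (C) for $w/K$.

For a test matrix $Q$, the bound on (\ref{mean}) gives $\tr Q(\bar G-G^\circ)\prec\gamma N$. By (\ref{weak}), the gradient of $\tr QG$ in the last noise is $O_\prec(L^C\varepsilon^{1/2}N)$. The Gaussian Poincar\'e inequality in $L^p$ now extends (E) down to $\eta/K$.

\subsection{Propagating (A)}
We use the notation of Section~\ref{s5}, with $w'=w/K$. Apply (\ref{ibp}) with $t=(1-e^{-2k})w$. By (D), its last term is $O_\prec(K\gamma)$ after weighting, so $P_kR(\nu)\prec1$ for $w'\le\nu\le w$.

Next, $\tr_1\Phi^2=\sum(\tr W_aW_{a'})W_aW_{a'}\prec\varepsilon^{10}n$ and $\tr_1\Phi_0^2\lesssim1/n$. So Lemma~\ref{compress} applies to $Y=(\Phi-\Phi_0)/\varepsilon$.

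Let $\Omega=\Lambda'_{w'}\Lambda^{-1}$, so that $\Omega^*\Omega=S$. The new value of $\Phi-\Phi_0$ is $K^{-1}(\Omega\otimes\Omega)(\Phi-\Phi_0)(\Omega\otimes\Omega)^*$. We use Lemma~\ref{compress} in the first factor and $S\prec K$ in the second. The new norm is $O_\prec(\varepsilon)$.

\subsection{Propagating (B)}
We prove the stronger bound
\begin{equation}\label{D}
D_{w/K}'\prec K^{-1}D_w+\min(D_w,\varepsilon).
\end{equation}
Regard the centered difference $\Phi-\Phi_0$ as a tensor $\cT\in\cH^{\otimes4}$ of norm $D_w$. Its contractions with $B$ in the index pairs $(1,2)$ and $(3,4)$ vanish. In the other four pairs they have norm at most $D_*$, where $D_*\prec\min(D_w,\varepsilon)$.

Since $D$ is a distance, $(D'_{w/K})^2\le K^{-2}\langle\cT,S^{\otimes4}\cT\rangle$. So it suffices to show, for $\nu_j\in[w/K,w]$, that
\begin{equation}\label{four}
\Big\langle\cT,\bigotimes_j\im R(\nu_j)\,\cT\Big\rangle\prec D_w^2+K^2D_*^2,
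\end{equation}
where some factors may be replaced by $1$. By (\ref{weak}) and the Poincar\'e inequality, the left side fluctuates by $O_\prec(K^C\varepsilon^{1/2}D_w^2)$. We need only bound its mean.

Add the noise gradually for $0\le t\le w$. Let $R_j$ be the weighted resolvent at time $t$ and at $\nu_j(t)=\nu_j+w-t$. By It\^o's formula, the drift of the unweighted resolvent is $G(\cS(G)-i)G$, which is negligible by (D). Here and below the relative errors are $O_\prec(K^{20}\gamma)=o(1)$.

The covariation of two factors is $w^{-1}(R_j\otimes R_l)\Phi(R_j\otimes R_l)\,dt$, where either resolvent may be conjugated. By (A) we may replace $\Phi$ by $|B\rangle\langle B|$. The covariation is then $w^{-1}Z\otimes Z\,dt$, where $Z=R_jBR_l$ is viewed as a vector in $\cH\otimes\cH$. By (\ref{weak}) again, contraction of a fixed tensor with $Z$ may be replaced by contraction with $\E Z$.

The same It\^o calculation gives, up to negligible errors in Hilbert--Schmidt norm,
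\[
\frac{d}{dt}\E Z=\E\Big[\frac{\tr G_jG_l}{\pi N}Z\Big].
\]
By the resolvent identity, (E) and (\ref{flat}), the coefficient may be replaced by $2/(\nu_j(t)+\nu_l(t))$ if exactly one resolvent is conjugated, and by $0$ otherwise. In the first case $Z=B+O((\nu_j+\nu_l)/w)$ at $t=0$. So in both cases
\[
\E Z=O\Big(\frac{w}{\nu_j(t)+\nu_l(t)}\Big)B+O_\HS(1).
\]
The square of this coefficient has integral $O(K)$ against $dt/w$.

For two factors and a fixed two-tensor $\cT'$, the mean is therefore $O(\|\cT'\|^2+K|\langle B,\cT'\rangle|^2)$ at all times. For four factors, contract $\cT$ with $\E Z$ and apply this bound to the remaining two. This gives (\ref{four}), hence (\ref{D}), and completes the induction.

\subsection{Proof of Proposition~\ref{final}}
First take $\varepsilon=N^{-100\beta}$, and choose $K$ so that the induction ends exactly at $n=N^{1000\beta}$. The number of steps is bounded. By (\ref{D}) and Proposition~\ref{initial}(c), at the end
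\[
D_w\prec N^{-c_0}n+\varepsilon\prec N^{-100\beta}.
\]
Then continue to $n=N^\beta$ with $\varepsilon=N^{-\beta/10}$ and smaller $L$ and $K$. The change of parameters only weakens $\mathcal P(w)$. By (\ref{D}), the bound on $D_w$ persists. \qed

\section{Collecting the bounds and proving Theorem~\ref{main}}\label{s7}

Fix a small $\beta$ and take $w$ as in Proposition~\ref{final}. Let $\gamma=N^{-c}$ with $c$ sufficiently small, and put $m=\gamma^{-1/20}$ and $t=m/N$. Condition on $H=H_{1-t}$, center the noise at scale $w$, and set $H'=H+\sqrt t\,V(\xi)$. As in Section~\ref{s6}, after a union bound over a net of energies we may translate $E$ to $0$. We must then study unit vectors $u$ with
\begin{equation}\label{quasi}
\|(H'-E')u\|\le N^{-5},\qquad|E'|\le t.
\end{equation}

Let $\varphi_k,E_k$ be the eigenvectors and eigenvalues of $H$ with $|E_k|\le w$, and let $P$ project onto their span. In this section $u(x)$ means $\langle v_x,u\rangle$. Proposition~\ref{final} holds for every smaller $\beta$, which has two consequences. First, $\varphi_k(x)\prec1$. Second, an interval $I\subset[-w,w]$ of length at least $N^{\delta-1}$ contains $N|I|(1+O_\prec(N^{-c_\delta}))$ eigenvalues, and
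\begin{equation}\label{block}
\frac1{N|I|}\sum_{E_k\in I}\varphi_k(x)\varphi_k(y)=J_0(d(x,y)/h)+O_\prec(N^{-c_\delta})
\end{equation}
for $d(x,y)\le h^{1-c}$. The eigenvalue count also holds for $H'$.

\subsection{Reduction to a deformed GOE}
Since $D_w\prec n^{-100}$, we may couple $\sqrt t\,PV(\xi)P$ with $\sqrt t\,\mathsf G$ plus a scalar of size $o(t)$, with error $O_\prec(tn^{-30})$. Here $\mathsf G$ is a GOE matrix on the range of $P$, with off-diagonal variance $1/\pi N$. Put
\[
A=PHP+\sqrt t\,\mathsf G .
\]

Let $\hat G$ be the inverse of $H'-E'$ compressed to the range of $1-P$. The Neumann series gives $\Lambda^{-1}(\hat G-(1-P)H^{-1})\Lambda^{-1}\prec\sqrt{m/n}$. We claim that
\begin{equation}\label{entries}
\langle V(\xi)\varphi_k,\hat GV(\xi)\varphi_l\rangle\prec\gamma,\qquad\langle v_x,\hat GV(\xi)\varphi_k\rangle\prec\gamma\sqrt N .
\end{equation}
We may replace $\hat G$ by $(1-P)H^{-1}$. By (\ref{weak}), the fluctuations are then $O_\prec(n^{-1/2})$ and $O_\prec(\sqrt{N/n})$. The second mean is zero, and the first is an entry of $\cS((1-P)H^{-1})$.

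Write $(1-P)H^{-1}=\re G(w)+Y$. The first term contributes $O_\prec(\gamma)$ by Proposition~\ref{final}. Since $\|\Lambda^{-1}Y\Lambda^{-1}\|_\HS\prec\sqrt n$, the second contributes $\delta_{kl}\tr Y/\pi N+O_\prec(n^{-1/2})$. As $Y$ is an odd function of $H$, the local law gives $\tr Y\prec\gamma N$. This proves (\ref{entries}).

Now eliminate $(1-P)u$ from (\ref{quasi}). By (\ref{entries}) and $\tr\Lambda_t^2\prec N$,
\[
\|\Lambda_t(A-E'')Pu\|\prec m\gamma\,\|\Lambda_t^{-1}Pu\|,
\]
where $E''$ is $E'$ shifted by the scalar above. Lemma~\ref{compare} applies to the GOE at scale $t$. It follows that $\|\Lambda_t^{-1}Pu\|\prec\sqrt t$, and then (\ref{entries}) gives $(1-P)u(x)\prec m\gamma$.

Let $\mathcal N$ be the spectral subspace of $A$ within $\vartheta=m^{-10}/N$ of $E''$. The component $u'$ of $Pu$ orthogonal to $\mathcal N$ satisfies $\|\Lambda_t^{-1}u'\|\prec(t/\vartheta)m\gamma\sqrt t$. Since $\|\Lambda_tv_x\|\prec\sqrt N$, we conclude that
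\begin{equation}\label{near}
u\text{ is within }O_\prec(m^{-7})\text{ of }\mathcal N,\text{ in }L^2\text{ and in }L^\infty .
\end{equation}
The argument applies equally for $|E'|\le10t$.

\subsection{Eigenvectors of $A$}
By Lemma~\ref{compare}, a unit vector $u$ in the spectral subspace of $A$ for $[-3t,3t]$ has coordinates satisfying
\begin{equation}\label{loc}
\sum_k|E_k|u_k^2\prec t .
\end{equation}

We first bound $\dim\mathcal N$, in the manner of \cite{AP}. Suppose $\dim\mathcal N\ge j$. By (\ref{loc}), among the $m^2$ levels nearest $0$ there are $j$ coordinates on which $\im(A-E''-i\vartheta)^{-1}\gtrsim1/\vartheta m^2$. The inverse of this $j\times j$ block of the resolvent has norm $O(\vartheta m^2)$. By Schur's formula it is the corresponding block of $\sqrt t\,\mathsf G$ plus an independent matrix. This event has probability $O(m^{-4j^2})$. There are $O(m^{2j+11})$ choices of coordinates and energy. So for any fixed $a$ there is $j_0$ such that $\dim\mathcal N\le j_0$ outside probability $N^{-a}$.

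Give the eigenvectors of $A$ independent random signs. Let $u$ be a unit combination, with fixed coefficients, of at most $j_0$ consecutive eigenvectors, on the event that their eigenvalues lie in $[-3t,3t]$. We claim that, for some $c_1>0$,
\begin{equation}\label{profile}
\max_ku_k^2\prec m^{-3/4},\qquad\sum_ku_k^2\varphi_k(x)\varphi_k(y)=J_0(d(x,y)/h)+O_\prec(N^{-c_1}).
\end{equation}

Apply (\ref{near}) to the eigenvectors of $H'$. It shows that $A$ has at least $cm^{1/4}$ eigenvalues in each subinterval of $[-4t,4t]$ of length $m^{1/4}/N$. By interlacing, so does each minor with one row and column removed. Schur's formula and the lower tail of the $\chi^2$ distribution then give $|(A-z)^{-1}_{kk}|\prec1/t$ at $\im z=m^{1/4}/N$. This implies the first bound in (\ref{profile}).

For the second, (\ref{loc}) lets us discard the levels with $|E_k|>m^{21/20}/N$. Divide the others into blocks of width $m^{1/20}/N$, and replace $E_k$ by a constant on each block. This shifts the Gaussian law of $A$ by a vector of squared Cameron--Martin norm $O(m^{3/20})$.

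The shifted law is invariant under independent rotations of the blocks. Condition on the orbit under these rotations, on the event that each block carries mass at most $m^{-2/3}$. For the original law, this event has overwhelming probability by the first bound. The sum in (\ref{profile}) is now a sum of independent terms, and (\ref{block}) gives its mean. By Hoeffding's inequality, a deviation of $m^{-1/10}$ has probability at most $\exp(-m^{2/5})$. By Cauchy--Schwarz, undoing the shift costs a square root and a factor $\exp(O(m^{3/20}))$. This proves (\ref{profile}).

\subsection{Union bound}
The law of $A$ is invariant under conjugation by diagonal sign matrices. So, given the numbers $|u_k|$,
\[
u(x)=\sum_k\pm|u_k|\varphi_k(x)
\]
has independent uniform signs. By (\ref{profile}), its terms are polynomially small and its covariance is that of Berry's wave, up to $O_\prec(N^{-c_1})$. Hoeffding's inequality on a net of points gives $\|u\|_\infty\le C\sqrt{\log N}$ outside probability $N^{-a}$.

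Consider a ball of radius $Rh$, where $1\le R\le N^{c_2}$ and $c_2$ is small. The kernel $J_0(|x-y|)$ has operator norm $O(R)$ on a Euclidean disc of radius $R$. So the map from the signs to $u$ has norm $O(R^{-1/2})$, from $\ell^2$ to $L^2$ of the ball with normalized area.

Let $F\in C_c^3(\R^l)$ and $y_1,\dots,y_l\in\R^2$, and average $F\big((u(\exp_x(hy_i)))_i\big)$ over the points and frames of the ball. The function $F$ is a difference of two convex Lipschitz functions. Talagrand's convex concentration inequality \cite{Ta} therefore shows that the average deviates from its mean by $\epsilon$ with probability at most
\begin{equation}\label{tal}
C\exp(-c_F\epsilon^2R).
\end{equation}
By Lindeberg's replacement, the mean is within $O_F(N^{-c})$ of its value for Berry's wave. The same inequality applies to the normalized $L^2$ norm on the ball, which is convex and whose square has mean $1+o(1)$.

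Take $R=C_{\epsilon,F}\log N$. We take a union bound over a net of centers, over the position of $\mathcal N$ in the spectrum, and over a $(1/\log N)$-net of coefficient vectors. The last net has only $(\log N)^{O(j_0)}$ elements, so the constants do not depend on $\kappa$. By (\ref{near}), the conclusions pass to every $u$ satisfying (\ref{quasi}).

By ellipticity, an eigenfunction with $|\lambda-1/h|\le h^{10}$ is uniformly within $O(h^6)$ of its projection to $\cH$, and that projection gives such a $u$. Outside probability $h^{20}$ we thus have (iii), and also (i) and (ii) to accuracy $\epsilon$ on all balls of radius $C_{\epsilon,F}h\log N$. Much larger balls are handled by averaging over these, since their boundary layers have negligible relative area.

Suppose $a_k\ge\omega_k^{-p}$. Then (\ref{amp}) holds with a fixed $\kappa$. We apply the Borel--Cantelli lemma to a sequence of frequencies $1/h$ with spacing $h^{10}$, for countably many $\epsilon$, $F$, $y_i$ and bounded sets of metrics. This proves (i)--(iii).

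For (iv), take $R=N^{c_2}$, and let $F$ be a fixed bump translated to height $\sqrt{c_3\log N}$. If $c_3$ is small, the mean is at least $N^{-c_3}$. By (\ref{tal}), now with a $(1/N)$-net of coefficients, every unit vector in $\mathcal N$ reaches this height up to $O(1)$. Hence $\|u\|_\infty\ge c\sqrt{\log\lambda}$. Sogge's local bound $\int_{B_r(z)}u^2\ge c(r/\lambda)u(z)^2$ \cite{So} then shows that (i) fails for $r=c'(\log\lambda)/\lambda$ with $c'$ small.

It remains to allow rapidly decreasing weights. For each large integer $j$ take $\kappa=1/4j$, together with the first $j$ tests, accuracies and bounded sets of metrics. Our estimates hold for $h\le h_j$, where $h_j$ does not depend on the weights as long as (\ref{amp}) holds. Choose $j(h)\to\infty$ monotonically, so slowly that $h\le h_{j(h)}$, and put $p(\omega)=j(1/\omega)$. The hypothesis of the theorem then implies (\ref{amp}) with $\kappa=1/4j(h)$ for small $h$, and Borel--Cantelli applies as before. \qed

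\section{Conclusion}

Theorem~\ref{main} does not apply to any specified metric. In particular it says nothing about constant curvature, which has probability zero. Dimension two was used to make a conformal change act as a potential, and to simplify the geometry in Section~\ref{s4}. Sections~\ref{s5} and~\ref{s6} use only the matrix estimates of Proposition~\ref{initial}, so they apply to any family for which those estimates can be checked.

\end{document}
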